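\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cT}{\mathcal T}\newcommand{\cJ}{\mathcal J}

\title{Discrete representations of three-manifold groups in bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ballas, Danciger and Lee embedded the fundamental groups of certain doubles of cusped hyperbolic three-manifolds discretely in $\SL_4\RR$, and pointed to the problem of finding the dimension needed for a general three-manifold group. We show that, up to finite index, this dimension is bounded, even for discrete representations. Every finitely generated three-manifold group virtually embeds in $\SL_6\CC$, and virtually embeds as a discrete subgroup of $\SL_n\RR$ for a universal $n$. For aspherical manifolds $n=37$ suffices. For closed manifolds with only hyperbolic pieces, glued in any way, the group $\SO(9,2)$ suffices.
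\end{abstract}

\maketitle

\section{Introduction}

Geometrization cuts a closed aspherical three-manifold along tori into pieces whose fundamental groups are matrix groups of very small size. The representations of two adjacent pieces almost never agree on the torus between them, so it is not clear that small matrices can describe the whole manifold. Thurston asked whether every three-manifold group embeds in $\GL_4\RR$ \cite[Problem 3.33]{Kirby}, and Button \cite{Button} showed that the answer is no. Whether some larger dimension always works is Problem 3.37(b) of \cite{K3}.

Ballas, Danciger and Lee \cite{BDL} approached the question through convex projective geometry. They proved that the double of a cusped hyperbolic three-manifold satisfying an infinitesimal rigidity condition has a properly convex projective structure, so that its fundamental group is a discrete subgroup of $\SL_4\RR$. Their theorem requires both the rigidity condition and the special gluing map. We show that, after passing to a finite cover, a fixed dimension works with no condition on the pieces or on the gluing.

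\begin{theorem}\label{thm:main}
Every compact aspherical three-manifold has a finite cover $N'$ such that:
\begin{enumerate}
\item $\pi_1N'$ admits a faithful representation into $\SL_6\CC$;
\item $\pi_1N'$ admits a discrete faithful representation into $\SL_{37}\RR$ which preserves a properly convex domain in $\RP^{36}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
Every finitely generated three-manifold group has a finite index subgroup which embeds in $\SL_6\CC$ and embeds discretely in $\SL_{705}\RR$.
\end{corollary}

Przytycki and Wise \cite{PW} proved linearity for mixed three-manifolds, with no bound on the dimension, even for a finite cover. Linearity of the remaining graph manifold groups was recently proved by Wise \cite{WiseGraph} and by Wu and Ye \cite{WuYe}. Wise's representations have dimension five on a subgroup of finite index, so part (1) is new only in the presence of hyperbolic pieces. We are not aware of an earlier uniform bound for discrete representations.

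For the manifolds that occur in Benoist's description \cite{Benoist} of convex projective three-manifolds, which are the subject of \cite{BDL}, a group of real rank two is enough.

\begin{theorem}\label{thm:hyp}
Let $N$ be a closed orientable irreducible three-manifold whose geometric decomposition has only hyperbolic pieces. Then a finite index subgroup of $\pi_1N$ admits a discrete faithful representation into $\SO(9,2)$ which preserves a properly convex domain in $\RP^{10}$.
\end{theorem}

If the pieces are drawn from a finite list, no cover is needed.

\begin{corollary}\label{cor:list}
Given finitely many orientable cusped hyperbolic three-manifolds, there is $n$ with the following property. If a closed orientable three-manifold is obtained by gluing any number of copies of them by any homeomorphisms of their boundary tori, then its fundamental group embeds discretely in $\SL_n\RR$.
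\end{corollary}

These results have limits. We do not remove the finite cover from Theorem~\ref{thm:main}, so Problem 3.37(b) is answered only in its virtual form. We do not claim that the dimensions are optimal. In our representations the groups of the decomposing tori are unipotent, and we do not obtain convex projective structures on the three-manifolds themselves.

\subsection{Cohomology classes with prescribed boundary values}
To glue a piece $M$ to its neighbors, we add to its holonomy representation a unipotent summand which imitates the cusps of the neighbors. This summand is made from cohomology classes of a finite cover of $M$, and these have to be controlled on \emph{every} boundary torus of the cover. Poincar\'e duality forbids prescribing their restrictions freely, because the restrictions span an isotropic subspace. Our main tool says that they can be prescribed up to sign.

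Here and below, if a torus $T'$ covers a torus $T$, we identify $H^1(T;\CC)$ with $H^1(T';\CC)$ by pullback.

\begin{theorem}\label{thm:signs}
Let $M$ be an orientable cusped hyperbolic three-manifold with boundary tori $T_1,\dots,T_k$, and let $x_i\in H^1(T_i;\ZZ)$ be nonzero. There are a finite cover $M'$ and classes $a_1,\dots,a_k\in H^1(M';\QQ)$ such that, for every boundary torus $T'$ of $M'$ lying over $T_i$,
\[
a_i|_{T'}=\pm x_i\qquad\text{and}\qquad a_j|_{T'}=0\quad(j\neq i).
\]
\end{theorem}

Surfaces with prescribed boundary slopes were constructed in \cite{PW}, and Wise's omnipotence theorem \cite{WiseOmni} gives a related kind of independent control over curves in graphs. The point of Theorem~\ref{thm:signs} is that it fixes the exact size of the restriction on all tori at once. The signs disappear on squaring, so sums of three squares of such classes realize any binary quadratic forms on the boundary tori. Adjusting quadratic forms on cusps until they match is an idea familiar from Leeb's work on nonpositively curved metrics \cite{Leeb}.

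\subsection{Gluing}
Once the boundary representations match, we twist each gluing by a unipotent transformation which commutes with the torus group. A generic twist gives a faithful representation, by an argument that goes back to Shalen \cite{Shalen} and is also in the spirit of \cite{WiseGraph}. For discreteness we pass to an invariant convex cone, where terms cannot cancel, and add one dimension. Adjacent pieces can then be moved far apart, as in the classical combination of Kleinian groups along a cusp \cite{Maskit}.

Section~\ref{sec:signs} proves Theorem~\ref{thm:signs}. Section~\ref{sec:pieces} constructs the representations of the pieces, and Section~\ref{sec:gluing} glues them. The results above are deduced in Section~\ref{sec:proofs}.

\section{Background}

\subsection{Three-manifolds}
A \emph{cusped hyperbolic three-manifold} is a compact three-manifold with nonempty toral boundary whose interior is complete hyperbolic of finite volume. A \emph{piece} is either an orientable cusped hyperbolic three-manifold or a product $F\times S^1$, where $F$ is a compact orientable surface with boundary and $\chi(F)<0$. We use the following known results; see \cite{AFW} for general background.

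\begin{enumerate}
\item[(F1)] A closed aspherical three-manifold is geometric, or has a finite orientable cover whose JSJ decomposition consists of pieces in the above sense. The fibers of adjacent product pieces are not parallel in their common torus.
\item[(F2)] Given a finite cover $M'$ of each piece $M$ of such a manifold, there is a finite cover of the whole manifold in which every piece lying over $M$ covers $M'$ \cite[Theorem A]{WZ}.
\item[(F3)] If $\gamma$ has infinite order in a cocompact Kleinian group, then some finite index subgroup has a homomorphism to $\ZZ$ which is nonzero on a power of $\gamma$ \cite{Agol}.
\end{enumerate}

In the remaining statements, $M$ is an orientable cusped hyperbolic three-manifold.

\begin{enumerate}
\item[(F4)] Some finite cover of $M$ has a nonzero rational first cohomology class which vanishes on the boundary \cite{CLR}.
\item[(F5)] The Thurston norm on $H^1(M;\RR)$ is a norm. The fibered classes are the rational points of finitely many disjoint open rational polyhedral cones, on each of which the norm is linear \cite{ThurstonNorm}.
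\item[(F6)] The fundamental group of a properly embedded incompressible two-sided surface of negative Euler characteristic is geometrically finite or is a virtual fiber group \cite{Bonahon,ThurstonNotes}.
\item[(F7)] If $H,H'<\pi_1M$ are geometrically finite, then $HH'$ is closed in the profinite topology. This is the double coset theorem of Minasyan and Mineh \cite{MM}, applied using the subgroup separability theorem of Wise \cite{WiseBook}.
\item[(F8)] There are finite covers of the boundary tori of $M$ such that any choice of further finite covers is induced, on every boundary torus, by a finite cover of $M$ \cite{WiseBook}; see also \cite[Section 7]{BDL}.
\end{enumerate}

\subsection{Graphs of groups}
Consider a finite connected graph of groups with vertex groups $\Gamma_v$. An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. Its group $\Delta_e<\Gamma_{o(e)}$ is identified with $\Delta_{\bar e}<\Gamma_{t(e)}$. Elements of the fundamental group based at $v_0$ are represented by words
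\begin{equation}\label{eq:word}
g_0e_1g_1\cdots e_mg_m,
\end{equation}
where $e_1\cdots e_m$ is a loop at $v_0$ and each $g_i$ belongs to the vertex group at the corresponding point of the loop. The word is \emph{reduced} if there is no $i$ with $e_{i+1}=\bar e_i$ and $g_i\in\Delta_{e_{i+1}}$. Every element outside $\Gamma_{v_0}$ is represented by a reduced word with $m\geq1$.

Suppose that each $\Gamma_v$ acts linearly on a space $E_v$, and that $L_e\colon E_{t(e)}\to E_{o(e)}$ are isomorphisms which intertwine the edge groups and satisfy $L_{\bar e}=L_e^{-1}$. Sending \eqref{eq:word} to $g_0L_{e_1}g_1\cdots L_{e_m}g_m$ then defines a representation of the fundamental group on $E_{v_0}$.

\section{Cohomology classes with prescribed boundary values}\label{sec:signs}

Fix $M$ and $x_1,\dots,x_k$ as in Theorem~\ref{thm:signs}. We first find a cover with a class of the correct slope on every cusp. The tree dual to this class will turn the problem into one about circles in a finite graph.

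\subsection{A non-fibered class}

\begin{lemma}\label{lem:class}
There are a finite cover $M_1$ of $M$ and a non-fibered class $\varphi\in H^1(M_1;\ZZ)$ such that, for each boundary torus $T$ of $M_1$ lying over $T_i$, we have $\varphi|_T=v_Tx_i$ with $v_T\in\QQ\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $m_i$ generate the kernel of $x_i$ in $\pi_1T_i$. For large $n$, the quotient of $\pi_1M$ by the elements $m_i^n$ is a cocompact Kleinian group in which each $\pi_1T_i$ has infinite image \cite{ThurstonNotes}. Apply (F3) to this quotient and pull back. For each $i$ we obtain a class on a finite cover of $M$ which is nonzero on some torus over $T_i$, and which restricts to a multiple of $x_j$ on every torus over $T_j$, for every $j$.

Let $M_1$ be a finite regular cover of $M$ which covers all of these and the cover in (F4). A generic rational combination $\varphi_0$ of the deck translates of the above classes has the required boundary values.

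Let $\psi\neq0$ be a rational class on $M_1$ vanishing on the boundary. All the classes $\varphi_0+t\psi$ have the same boundary values. If they were fibered for every rational $t$, then by (F5) the whole real line would lie in one fibered cone. The norm of $\varphi_0+t\psi$ would be a nonnegative affine function of $t\in\RR$, hence constant. This is impossible, since $\psi$ has positive norm. Take for $\varphi$ an integral multiple of a non-fibered rational point of the line.
\end{proof}

\subsection{Axes of the cusps}
Represent $\varphi$ by a norm-minimizing co-oriented surface $\Sigma$ with as few boundary components as possible and with no null-homologous component. Then $\Sigma$ is incompressible and its components have negative Euler characteristic. Its boundary curves on each torus are coherently co-oriented, since two adjacent curves with opposite co-orientations could be joined by an annulus.

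Every component of $\Sigma$ is geometrically finite. Otherwise, by (F6), $\varphi$ would vanish on a virtual fiber group. Its kernel would then be finitely generated, and $\varphi$ would be fibered by Stallings' theorem.

Let $\Gamma_1=\pi_1M_1$, and let $\cT$ be the tree dual to the preimage of $\Sigma$ in the universal cover. The co-orientation directs its edges. For a parabolic point $\xi$ with stabilizer $\Delta_\xi<\Gamma_1$, the boundary plane at $\xi$ crosses the lifts of $\Sigma$ in a consistent direction. It therefore determines a directed line $A_\xi\subset\cT$, which we call an \emph{axis}. An element $p\in\Delta_\xi$ translates $A_\xi$ by $\varphi(p)$ edges.

\begin{lemma}\label{lem:two}
Each axis $A_\xi$ contains two edges which do not both lie on $A_{\xi'}$ for any $\xi'\neq\xi$.
\end{lemma}

\begin{proof}
Let $e$ be an edge of $A_\xi$ and let $H$ be its stabilizer. The group $H\cap\Delta_\xi$ is the kernel of $\varphi|_{\Delta_\xi}$, which is infinite cyclic. Since $H$ is geometrically finite, this group acts cocompactly on $\Lambda_H\setminus\{\xi\}$, where $\Lambda_H$ is the limit set. So $\Lambda_H\setminus\{\xi\}$ lies in a strip in the plane $\partial\HH^3\setminus\{\xi\}$.

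Choose $p\in\Delta_\xi$ moving this strip off itself. If $e$ and $pe$ both lie on $A_{\xi'}$, then a parabolic element fixing $\xi'$ belongs to $H\cap pHp^{-1}$. Hence $\xi'\in\Lambda_H\cap p\Lambda_H=\{\xi\}$.
\end{proof}

\begin{lemma}\label{lem:graph}
There is a finite index subgroup $\Gamma_3<\Gamma_1$ such that each axis wraps around an embedded circle in the finite graph $G=\Gamma_3\backslash\cT$, and axes which wrap around the same circle lie in the same $\Gamma_1$-orbit.
\end{lemma}

\begin{proof}
Choose one parabolic point $\xi$ in each $\Gamma_1$-orbit, and a pair of edges $(e,e')$ of $A_\xi$ as in Lemma~\ref{lem:two}. Let $H,H'$ be their stabilizers. Consider the ordered pairs $(f,f')$ of edges which lie on an axis $A_{\xi'}$ with $\xi'\notin\Gamma_1\xi$, at the same distance from each other as $e$ and $e'$. They form finitely many $\Gamma_1$-orbits, and by Lemma~\ref{lem:two} none of these contains $(e,e')$.

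We claim that there is a finite index normal subgroup $\Gamma_2<\Gamma_1$ such that no such pair satisfies both $f\in\Gamma_2e$ and $f'\in\Gamma_2e'$. Only the orbits containing a pair $(e,ge')$ with $g\in\Gamma_1$ need attention. For each of them $g\notin HH'$, so by (F7) we can arrange that $g\notin\Gamma_2HH'$. If $\gamma e\in\Gamma_2e$ and $\gamma ge'\in\Gamma_2e'$ for some $\gamma\in\Gamma_1$, then $\gamma\in\Gamma_2H$ and $\gamma g\in\Gamma_2H'$. This gives $g\in\Gamma_2HH'$, a contradiction. The claim follows, and we can take one $\Gamma_2$ for all the chosen points $\xi$.

The axes project to finitely many periodic directed paths in $\Gamma_2\backslash\cT$. These paths are immersed, because they are directed. By the claim and the normality of $\Gamma_2$, axes in different $\Gamma_1$-orbits project to different paths. By M.~Hall's theorem \cite{Hall}, there is a finite regular cover $G$ of $\Gamma_2\backslash\cT$ in which every lift of each of these paths wraps around an embedded circle. Let $\Gamma_3$ be the preimage of $\pi_1G$ under $\Gamma_2\to\pi_1(\Gamma_2\backslash\cT)$.
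\end{proof}

\subsection{Separating circles in a graph}
The \emph{mean} of a $1$-cochain on an oriented circle is its value on the circle divided by the number of edges.

\begin{lemma}\label{lem:wave}
Let $\mathcal C$ be a finite set of oriented embedded circles in a finite connected graph $G$, no two with the same image. There are a finite cover $\widehat G$ and rational $1$-cochains $b_C$ on $\widehat G$, for $C\in\mathcal C$, with the following property. The mean of $b_C$ is $\pm1$ on every circle over $C$, and is $0$ on every circle over another member of $\mathcal C$.
\end{lemma}

\begin{proof}
The classes $[C]\in H_1(G;\ZZ)$ are primitive and pairwise linearly independent. For each $C$ choose $f_C\in H^1(G;\ZZ)$ which vanishes on $C$ and on no other member of $\mathcal C$. Let $n\geq2$ be a power of two dividing none of the nonzero numbers $f_C(C')$. Let $\widehat G$ be the cover with deck group $D=H_1(G;\ZZ/n)$. Define $w\colon\ZZ/n\to\{\pm1\}$ to be $1$ on $0,\dots,n/2-1$ and $-1$ elsewhere, so that $w(j+n/2)=-w(j)$.

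Fix an edge of $C$, oriented along $C$, and a lift $e$ of it. Writing $|C|$ for the number of edges of $C$, set
\[
b_C(g\cdot e)=|C|\,w(f_C(g))\qquad(g\in D),
\]
and let $b_C$ vanish on all other edges.

A circle over $C'\in\mathcal C$ has $n|C'|$ edges. Either it contains no translate of $e$, or the translates it contains are $(g+j[C'])\cdot e$, for some $g$ and all $j\in\ZZ/n$. If $C'=C$, then $b_C$ has the same value $\pm|C|$ on these $n$ edges, and the mean is $\pm1$. If $C'\neq C$, the residues $f_C(g)+jf_C(C')$ run uniformly through a coset of a nontrivial subgroup of $\ZZ/n$. Such a subgroup contains $n/2$, so the values of $w$ cancel in pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Apply Lemma~\ref{lem:wave} to the directed circles around which the axes wrap in the graph $G$ of Lemma~\ref{lem:graph}. Each such circle $C$ is associated with a unique boundary torus $T(C)$ of $M_1$. Let $M'$ be the cover corresponding to the preimage of $\pi_1\widehat G$ in $\Gamma_3$. Each $b_C$ defines a class in $H^1(M';\QQ)$.

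An element $p$ of a peripheral subgroup of $\pi_1M'$ maps to a loop which runs around a circle of $\widehat G$, with signed length $\varphi(p)$. So on a boundary torus of $M'$, the class $b_C$ restricts to $\pm\varphi=\pm v_{T(C)}x_i$ if that circle lies over $C$, and to zero otherwise. The classes
\[
a_i=\sum_{C\,:\,T(C)\text{ lies over }T_i}v_{T(C)}^{-1}\,b_C
\]
have the required restrictions.
\end{proof}

\section{Representations of the pieces}\label{sec:pieces}

For a torus $T$ and a nonzero $\sigma\in H^1(T;\CC)$, let $J(\sigma)$ be the representation
\[
p\longmapsto\begin{pmatrix}1&\sigma(p)\\0&1\end{pmatrix}
\]
of $\pi_1T$. Its isomorphism class depends only on the line $\CC\sigma$.

Let $M$ be a piece. If $M$ is hyperbolic, let $V\colon\pi_1M\to\SL_2\CC$ be a lift of its holonomy. If $M=F\times S^1$, let $V$ be a lift of the holonomy of a finite area hyperbolic structure on the interior of $F$, taken to be trivial on the fiber. On a congruence subgroup of odd level, every peripheral element has trace $2$. On the boundary tori over $T$, the representation $V$ is then $J(\sigma_{M,T})$ for a class $\sigma_{M,T}\in H^1(T;\CC)$, well defined up to scale. This class is injective on $\pi_1T$ in the hyperbolic case. In the product case its kernel is the fiber direction.

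Let $\cJ<\SL_6\CC$ be the group of block matrices
\[
\begin{pmatrix}I&u'&z\\0&g&u\\0&0&I\end{pmatrix},\qquad g\in\SL_2\CC,
\]
with $2\times2$ blocks. It preserves a flag $W_1\subset W_2\subset W=\CC^6$ with $\dim W_j=2j$. We write $Z(z)$ for the element with $g=I$ and $u=u'=0$. These elements form a central subgroup $Z$.

\begin{definition}
A representation of the fundamental group of a finite cover of $M$ into $\cJ$ is \emph{admissible} if it is discrete and faithful, its middle block is $V$, and each peripheral subgroup acts as a sum of three representations $J(\sigma)$, with fixed subspace $S$ satisfying $W_1\subset S\subset W_2$.
\end{definition}

Admissibility passes to further finite covers. Note that $\dim S=3$, and that a peripheral subgroup acts trivially on $W/S$.

\begin{proposition}\label{prop:pieces}
Let $M$ be a piece. For each boundary torus $T$ let $\sigma'_T,\sigma''_T\in H^1(T;\CC)$ be linearly independent. If $M$ is a product, assume that both are nonzero on the fiber. Then some finite cover of $M$ has an admissible representation which restricts to
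\[
J(\sigma_{M,T})\oplus J(\sigma'_T)\oplus J(\sigma''_T)
\]
on every boundary torus over $T$. If $M$ is hyperbolic, the cover can be chosen independently of the classes $\sigma'_T,\sigma''_T$.
\end{proposition}

\begin{proof}[Proof for hyperbolic pieces]
On each boundary torus $T_i$ fix three pairwise independent integral classes $x_i,y_i,z_i$. Apply Theorem~\ref{thm:signs} three times, and pass to a common cover on which peripheral traces are $2$. We obtain classes $a_i,b_i,c_i$ restricting to $\pm x_i,\pm y_i,\pm z_i$ over $T_i$, and to zero over the other tori.

The squares $x_i^2,y_i^2,z_i^2$ form a basis of the quadratic forms on $H_1(T_i;\CC)$. So there are complex numbers $\alpha_i,\beta_i,\gamma_i$ with
\[
\sigma'_{T_i}\sigma''_{T_i}=\alpha_i^2x_i^2+\beta_i^2y_i^2+\gamma_i^2z_i^2 .
\]
Put $A=\sum\alpha_ia_i$, $B=\sum\beta_ib_i$ and $C=\sum\gamma_ic_i$, and set
\[
\Phi=\begin{pmatrix}A+\sqrt{-1}\,B&C\\-C&A-\sqrt{-1}\,B\end{pmatrix}.
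\]
This is a homomorphism into the additive group of $2\times2$ matrices. On every torus over $T_i$, whatever the signs,
\[
\det\Phi=A^2+B^2+C^2=\sigma'_{T_i}\sigma''_{T_i}.
\]
On such a torus write $\Phi=\sigma'_{T_i}P+\sigma''_{T_i}Q$. Then $P$ and $Q$ are singular and $P+Q$ is invertible. So $P$ and $Q$ have rank one, with distinct kernels and distinct images. After a change of basis in the source and in the target, $\Phi=\operatorname{diag}(\sigma'_{T_i},\sigma''_{T_i})$.

The representation with $g=V$, $u=u'=0$ and $z=\Phi$ therefore has the required restrictions. It is discrete and faithful because $V$ is.
\end{proof}

The construction for product pieces is a variant of Wise's use of a Heisenberg summand \cite{WiseGraph}.

\begin{proof}[Proof for product pieces]
Pass to a cover in which $F$ has genus $h\geq2$ and peripheral traces are $2$. Let $t$ be the fiber, and write
\[
\pi_1F=\Big\langle p_1,q_1,\dots,p_h,q_h,c_1,\dots,c_r\ \Big|\ \prod[p_i,q_i]\prod c_j=1\Big\rangle .
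\]
On the $j$th boundary torus normalize $\sigma'(t)=\sigma''(t)=1$, and put $C_j=\operatorname{diag}(\sigma'(c_j),\sigma''(c_j))$.

Choose relative cocycles $u_1,u_2$ on $(F,\partial F)$ with coefficients in $V$, and $u'_1,u'_2$ with coefficients in $V^*$. Used as the columns of $u$ and the rows of $u'$, they define a homomorphism $\pi_1F\to\cJ/Z$ with middle block $V$. Since they are trivialized on the boundary, the image of $c_j$ has a lift $\tilde c_j$ conjugate in $\cJ$ to $\operatorname{diag}(I,V(c_j),I)$. For any lifts $\tilde p_i,\tilde q_i$ we have
\[
\prod[\tilde p_i,\tilde q_i]\prod\tilde c_j=Z(\omega).
\]
The matrix $\omega$ is the relative obstruction class of the central extension $\cJ\to\cJ/Z$. The cocycle of this extension is the matrix product of the blocks $u'$ and $u$. So, up to an overall sign, $\omega$ is the matrix of cup products $\langle u'_i\cup u_j,[F,\partial F]\rangle$.

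By Poincar\'e duality, the rank of this cup product pairing is the dimension of the image of $H^1(F,\partial F;V)$ in $H^1(F;V)$. This dimension is at least
\[
-2\chi(F)-\dim H^1(\partial F;V)=4h-4+r\geq2 .
\]
Hence $\omega$ can be any $2\times2$ matrix. We choose $\omega=-\sum C_j$. Then
\[
p_i\mapsto\tilde p_i,\qquad q_i\mapsto\tilde q_i,\qquad c_j\mapsto\tilde c_jZ(C_j),\qquad t\mapsto Z(I)
\]
defines a representation with the required restrictions. It is discrete and faithful, because $V$ is discrete and faithful on $\pi_1F$ and $\langle t\rangle$ maps isomorphically to a discrete subgroup of $Z$.
\end{proof}

We record the one geometric property of admissible representations needed for gluing. Choose a peripheral subgroup $\Delta_e$ for each boundary torus $e$ of the cover, with fixed subspace $S_e$. Fix norms on the spaces involved.

\begin{lemma}\label{lem:horoball}
There is $c>0$ such that the following holds for all $e,e'$ and all group elements $g$, unless $e=e'$ and $g\in\Delta_e$. The element $g$ maps $S_e\setminus W_1$ into $W_2\setminus S_{e'}$, and the induced map $S_e\to W/S_{e'}$ has norm at least $c$.
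\end{lemma}

\begin{proof}
The line $S_e/W_1\subset W_2/W_1$ is the parabolic fixed point of $V(\Delta_e)$. Let $w_e$ span it. The induced map $S_e/W_1\to W_2/S_{e'}$ is a fixed nonzero multiple of the scalar $\det(w_{e'},V(g)w_e)$. This scalar is nonzero, because the two parabolic points are distinct. It is bounded away from zero, because the cusps have an invariant family of disjoint horoball neighborhoods.
\end{proof}

\section{Gluing}\label{sec:gluing}

\subsection{Faithful gluing}

\begin{proposition}\label{prop:faithful}
Suppose that each piece of a closed three-manifold $N$ carries an admissible representation, and that the two representations on each decomposing torus are isomorphic. Then $\pi_1N$ embeds in $\SL_6\CC$.
\end{proposition}

\begin{proof}
Choose intertwiners $\tau_e\in\SL_6\CC$ with $\tau_{\bar e}=\tau_e^{-1}$. They satisfy $\tau_eS_{\bar e}=S_e$. For one orientation of each edge, choose a linear map $\nu_e\colon W\to W$ with kernel $S_{\bar e}$ and image $S_e$, and put $\nu_{\bar e}=-\tau_e^{-1}\nu_e\tau_e^{-1}$. For every $s\in\CC$, the maps
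\[
L_e=\tau_e+s\nu_e
\]
have determinant one, intertwine the edge groups, and satisfy $L_{\bar e}=L_e^{-1}$. They define a representation $\rho_s$ of $\pi_1N$.

For a generic choice, $\nu_e(W_2)\not\subset W_1$ for every oriented edge $e$. Since $W_2/S_{\bar e}$ is a line, $\nu_e$ then maps $W_2\setminus S_{\bar e}$ into $S_e\setminus W_1$.

Let \eqref{eq:word} be reduced, with $m\geq1$. Its image under $\rho_s$ is a polynomial in $s$, in which the coefficient of $s^m$ is
\[
g_0\nu_{e_1}g_1\cdots\nu_{e_m}g_m .
\]
Apply this to a vector which $g_m$ sends into $W_2\setminus S_{\bar e_m}$. By Lemma~\ref{lem:horoball}, the successive images lie alternately in $S_{e_i}\setminus W_1$ and in $W_2\setminus S_{\bar e_{i-1}}$. So the coefficient is nonzero, and the word maps to the identity for only finitely many $s$. The base vertex group is represented faithfully for all $s$. Hence $\rho_s$ is faithful for all but countably many $s$.
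\end{proof}

\subsection{Discrete gluing}
A \emph{proper cone} is a closed convex cone with nonempty interior which contains no line.

\begin{theorem}\label{thm:cones}
Consider a finite connected graph of groups with at least one edge, together with the following data.
\begin{enumerate}
\item For each vertex $v$, a discrete faithful representation of $\Gamma_v$ on a real vector space $E_v$, preserving a proper cone $C_v$.
\item For each oriented edge $e$, an isomorphism $\tau_e\colon E_{t(e)}\to E_{o(e)}$ intertwining the edge groups, with $\tau_eC_{t(e)}=C_{o(e)}$ and $\tau_{\bar e}=\tau_e^{-1}$.
\item For each $e$, a nonzero vector $n_e\in C_{o(e)}$ and a nonzero linear form $\ell_e$ which is nonnegative on $C_{o(e)}$. Both are $\Delta_e$-invariant, and
\[
\ell_e(n_e)=0,\qquad\tau_en_{\bar e}=n_e,\qquad\ell_e\circ\tau_e=\ell_{\bar e}.
\]
\end{enumerate}
Suppose that there is $c>0$ such that, whenever $o(e)=o(e')=v$ and $g\in\Gamma_v$,
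\begin{equation}\label{eq:star}
\ell_{e'}(gn_e)\geq c\qquad\text{unless $e=e'$ and $g\in\Delta_e$.}
\end{equation}
Choose $s>0$ with $s^2c\geq20$, and numbers $s_e=-s_{\bar e}\in\{\pm s\}$. Let $\Gamma_v$ act on $E_v\oplus\RR$, trivially on the second factor, and put
\begin{equation}\label{eq:twist}
L_e(x,y)=\Big(\tau_ex+\big(s_ey+\tfrac12s^2\ell_{\bar e}(x)\big)n_e,\ \ y+s_e\ell_{\bar e}(x)\Big).
\end{equation}
These maps define a discrete faithful representation of the fundamental group on $E_{v_0}\oplus\RR$, which preserves a properly convex domain in the associated projective space.
\end{theorem}

\begin{proof}
By (3), the maps $L_e$ intertwine the edge groups, and substitution gives $L_{\bar e}L_e=\mathrm{id}$. So they define a representation.

Say that $(x,y)$ is \emph{ready for $e$} if $x\in C_{t(e)}$ and the number $\lambda=\ell_{\bar e}(x)$ satisfies $|y|\leq s\lambda/4$. In that case $(x',y')=L_e(x,y)$ satisfies
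\begin{equation}\label{eq:step}
x'-\tfrac14s^2\lambda\,n_e\in C_{o(e)},\qquad\tfrac34s\lambda\leq|y'|\leq\tfrac54s\lambda .
\end{equation}
Suppose that $e'ge$ is part of a reduced word. By \eqref{eq:star} and \eqref{eq:step},
\[
\ell_{\bar e'}(gx')\geq\tfrac14s^2c\,\lambda\geq5\lambda .
\]
So $(gx',y')$ is ready for $e'$, and the value of $\lambda$ has not decreased.

Fix $x_0$ in the interior of $C_{v_0}$. There is $\varepsilon>0$ such that $x-\varepsilon n_e\in C_{v_0}$ for all $x$ near $x_0$ and all $e$ with origin $v_0$. Then $\ell_e(gx)\geq\varepsilon c$ for $g\in\Gamma_{v_0}\setminus\Delta_e$, while $\ell_e(gx)=\ell_e(x)$ for $g\in\Delta_e$. Hence there are $c_1>0$ and an open neighborhood $U$ of $(x_0,0)$ such that, for all $(x,y)\in U$, all $g\in\Gamma_{v_0}$ and all $e$ with origin $v_0$,
\[
gx\in C_{v_0},\qquad\ell_e(gx)\geq c_1,\qquad|y|\leq sc_1/4 .
\]

Now apply a reduced word with $m\geq1$ to a point of $U$, reading from right to left. By induction, the vector is ready for each edge when it meets it, with $\lambda\geq c_1$. By \eqref{eq:step}, the last coordinate of the result has absolute value at least $\frac34sc_1$. Applying this to $(x_0,0)$ shows that the elements outside $\Gamma_{v_0}$ stay away from the identity. Together with (1), this proves that the representation is discrete and faithful.

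Finally, choose a linear form $f$ which is positive on $C_{v_0}\setminus\{0\}$. It dominates a positive multiple of each $\ell_e$ on $C_{v_0}$. So $f(gx)$ is bounded below for $(x,y)\in U$ and $g\in\Gamma_{v_0}$. By \eqref{eq:star}, so is $f(gn_e)$. It follows from \eqref{eq:step} that the orbit of $U$ lies in the proper cone
\[
\{(x,y):x\in C_{v_0},\ |y|\leq Kf(x)\}
\]
for some $K$. The convex cone generated by this orbit is open and invariant, and its projectivization is the required domain.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Aspherical manifolds}
Let $E$ be the $36$-dimensional real space of Hermitian tensors in $W\otimes\overline W$, and let $C\subset E$ be the proper cone of positive semidefinite tensors. The action of $\SL_6\CC$ on $E$ preserves $C$ and gives a proper homomorphism to $\SL_{36}\RR$ with finite kernel. A torsion-free discrete subgroup of $\SL_6\CC$ therefore acts discretely and faithfully on $E$.

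\begin{proof}[Proof of Theorem~\ref{thm:main}]
A compact aspherical three-manifold with boundary is a retract of a closed one, by Davis' reflection construction \cite{Davis}. So we may assume that the manifold $N$ is closed.

Suppose first that $N$ is geometric. It suffices to embed a finite index subgroup discretely in $\SL_6\CC$, and to let it act on $E\oplus\RR$ preserving $C\times\RR_{\geq0}$. This is standard for hyperbolic, Euclidean, Nil and Sol manifolds. In the remaining cases, $N$ is finitely covered by a circle bundle over a closed orientable surface of genus at least two. Its group has the relation $\prod[p_i,q_i]=t^d$, where $d$ is the Euler number. The construction for product pieces applies, with $r=0$ and $\omega=dI$.

Otherwise, pass to a cover as in (F1). For each decomposing torus $T$, between pieces $M$ and $M^\dagger$, choose $\theta_T\in H^1(T;\CC)$ which is injective on $\pi_1T$ and is proportional to neither $\sigma_{M,T}$ nor $\sigma_{M^\dagger,T}$. Apply Proposition~\ref{prop:pieces} to each piece $M$, with
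\[
\sigma'_T=\sigma_{M^\dagger,T},\qquad\sigma''_T=\theta_T .
\]
If $M$ is a product, then $\sigma_{M^\dagger,T}$ is nonzero on its fiber: either this class is injective, or its kernel is the fiber of $M^\dagger$, which is a different direction.

By (F2), there is a finite cover $N'$ all of whose pieces carry the resulting admissible representations. On both sides of a torus over $T$, the representation is
\[
J(\sigma_{M,T})\oplus J(\sigma_{M^\dagger,T})\oplus J(\theta_T).
\]
Proposition~\ref{prop:faithful} now gives (1).

For (2), apply Theorem~\ref{thm:cones} with $E_v=E$ and $C_v=C$, and with $\tau_e$ induced by intertwiners in $\SL_6\CC$. For one orientation of each edge, take a basis $(w_j)$ of $S_e$ and a basis $(f_i)$ of $(W/S_e)^*$. Put
\[
n_e=\sum_jw_j\otimes\bar w_j,\qquad\ell_e=\sum_if_i\otimes\bar f_i ,
\]
and transport the bases by the intertwiner to define $n_{\bar e}$ and $\ell_{\bar e}$. Condition (3) holds because $\Delta_e$ acts trivially on $S_e$ and on $W/S_e$. The number $\ell_{e'}(gn_e)$ is the squared Hilbert--Schmidt norm of the map $S_e\to W/S_{e'}$ induced by $g$. So \eqref{eq:star} follows from Lemma~\ref{lem:horoball}. All the maps involved have determinant one, and we obtain the required representation into $\SL_{37}\RR$.
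\end{proof}

\subsection{Manifolds with hyperbolic pieces}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
If $N$ is hyperbolic, use $\SO_0(3,1)<\SO_0(9,1)$, acting on the product of the Lorentz cone with a half-line. Otherwise, pass to a cover as in (F1); its pieces are hyperbolic.

Let $M$ be a piece, and let $q_i$ be the Euclidean cusp metric which the adjacent piece induces on the boundary torus $T_i$. In a reduced integral basis, $q_i=ax^2+2bxy+cy^2$ with $0\leq2b\leq a\leq c$. Thus
\[
q_i=(a-b)x^2+(c-b)y^2+b(x+y)^2
\]
is a nonnegative combination of three squares of integral classes. By Theorem~\ref{thm:signs}, some finite cover $M'$ has a homomorphism $\phi\colon\pi_1M'\to\RR^3$ with $|\phi|^2=q_i$ on every torus over $T_i$. Regard $\RR^3$ as the group of translations fixing a point of $\partial\HH^4$.

Let $\pi_1M'$ act on $\RR^{4,1}\oplus\RR^{4,1}$: on the first summand by its hyperbolic holonomy in $\SO_0(3,1)<\SO_0(4,1)$, and on the second through $\phi$. This action is discrete and faithful, and preserves the product of the two future cones. By (F2), a finite cover of $N$ carries these representations on all of its pieces.

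Two homomorphisms $\ZZ^2\to\RR^3$ which induce proportional quadratic forms differ by a similarity of $\RR^3$, that is, by an isometry of $\HH^4$. So across each torus there is an isometric intertwiner $\tau_e$ which exchanges the two summands and preserves the product of the cones.

Let $n_e$ be the sum of two future null vectors fixed by $\Delta_e$, one in each summand, chosen so that $\tau_en_{\bar e}=n_e$. Put $\ell_e=-\langle n_e,\cdot\rangle$. In $\ell_{e'}(gn_e)$ the second summand contributes zero. The contribution of the first is bounded below as \eqref{eq:star} requires, because the cusps have disjoint horoball neighborhoods. So Theorem~\ref{thm:cones} applies.

Since $n_e$ is null, the maps \eqref{eq:twist} preserve the quadratic form $\langle x,x\rangle+y^2$, which has signature $(9,2)$. A subgroup of index at most two therefore maps into $\SO(9,2)$.
\end{proof}

\subsection{Application: all three-manifold groups}

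\begin{proof}[Proof of Corollary~\ref{cor:all}]
By Scott's core theorem, the prime decomposition and the sphere theorem, a finite index subgroup is a free product of finitely many finite groups and groups of compact aspherical three-manifolds. Here $\ZZ$ is the group of a solid torus. Map each factor to a finite quotient whose kernel is trivial or satisfies Theorem~\ref{thm:main}, and take the kernel of the map to the product of these quotients. By the Kurosh theorem, this is a free product $G_1*\cdots*G_r$ of torsion-free groups, each of which embeds in $\SL_6\CC$ and embeds discretely in $\SL_{37}\RR$. We may assume that $r\geq2$.

The $G_i$ contain no nontrivial scalar matrices, so their free product embeds in $\SL_6\CC$ by Shalen's theorem on free products \cite{Shalen}.

For discreteness, view the free product as a graph of groups with trivial edge groups. Let $\SL_{37}\RR$ act on the $704$-dimensional space $\operatorname{Sym}^2\RR^{37}\oplus\RR$, preserving the proper cone
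\[
\{(x,t):x\text{ is positive semidefinite},\ 0\leq t\leq(\det x)^{1/37}\}.
\]
For the edges $e$ at a vertex $v$, choose positive definite matrices $x_e$ of determinant one in distinct $G_v$-orbits. Choose $\tau_e\in\SL_{37}\RR$ taking $x_{\bar e}$ to $x_e$, and put
\[
n_e=(x_e,1),\qquad\ell_e(x,t)=\operatorname{tr}(x_e^{-1}x)-37t .
\]
By the inequality of arithmetic and geometric means, $\ell_e$ is nonnegative on the cone. Moreover, $x\mapsto\ell_e(x,1)$ is a proper function on the symmetric space of $\SL_{37}\RR$ which vanishes only at $x_e$. Since $G_v$ acts freely and properly on that space, \eqref{eq:star} holds. Theorem~\ref{thm:cones} gives a discrete embedding in $\SL_{705}\RR$.
\end{proof}

\subsection{Application: a fixed list of pieces}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
For each manifold $M$ on the list, let $M'$ be the cover given by Proposition~\ref{prop:pieces}. It does not depend on the gluing. By (F8), there are an integer $d$ and finite covers $\widehat M\to M'$ such that every boundary torus of $\widehat M$ covers a torus $T$ of $M$ by the subgroup $d\,\pi_1T$. Let $D$ be a common multiple of the degrees $\deg(\widehat M\to M)$.

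Given a glued manifold $N$, take $D/\deg(\widehat M\to M)$ copies of $\widehat M$ for each piece of type $M$. There are then $D/d^2$ tori over each side of each decomposing torus. The gluing maps lift, because the subgroups $d\,\pi_1T$ are characteristic. This produces a cover of $N$ of degree $D$.

The proof of Theorem~\ref{thm:main} applies to any component of this cover without passing to a further one. Induce the resulting representation to $\pi_1N$, add a character to correct the determinant, and add trivial summands if necessary. We obtain a discrete faithful representation of $\pi_1N$ into $\SL_{37D+1}\RR$.
\end{proof}

\end{document}
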